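# The Proper Forcing Axiom implies that there is a universal graph on $\omega_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a graph on $\omega_1$ into which any graph of size $\aleph_1$ can be embedded by a proper forcing. Hence PFA, and even its bounded form BPFA, implies that there is a universal graph of size $\aleph_1$. The same holds for functions $\omega_1^n\to\omega_1$, for hypergraphs, and for the relational classes with 3-amalgamation specified below. Without large cardinals, we show that these conclusions are consistent with Martin's Axiom and $2^{\aleph_0}=\aleph_2$.

## 1. Introduction

A graph of size $\aleph_1$ is *universal* if every graph of size $\aleph_1$ is isomorphic to an induced subgraph of it. Under CH there is a saturated graph of size $\aleph_1$, and it is universal. When CH fails there is no saturated graph of that size.

### Previous results

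- Shelah [S1, S2] proved that a universal graph on $\omega_1$ is consistent with $\neg$CH.
- Mekler [Me] extended this to relational classes with amalgamation for $\mathcal P^-(3)$-diagrams and finitely many isomorphism types of each finite size.
- Shelah and Steprāns [SS] obtained universal graphs together with various values of $\mathfrak b$ and $\mathfrak d$. They also found a model with a universal graph but no universal function $[\omega_1]^2\to\omega$.
- Guzmán [G] showed that even *weakly* universal functions, for which an embedding may relabel the colours, can fail to exist.

The positive results come from iterations built for the purpose. Only weaker forms of universality had been derived from forcing axioms. Inamdar obtained weakly universal functions from Martin's Axiom for Knaster posets (see [G, SS]). Larson, Miller, Steprāns and Weiss obtained a universal function on $\omega_1\times\omega$ from $\mathrm{MA}_{\aleph_1}$. They asked whether $\mathrm{MA}_{\aleph_1}$ yields a universal function $\omega_1\times\omega_1\to\omega_1$, and whether this is "consistent one way or the other" [LMSW, §5 of the arXiv version].

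Non-existence is known to be consistent with $\mathrm{MA}_{\aleph_1}$; we recall an argument in §6. To my knowledge, it was open whether PFA decides the existence of a universal graph, and even whether a universal graph is compatible with $\mathrm{MA}_{\aleph_1}$.

### New results

**Theorem A.** *There is, in ZFC, a function $u:[\omega_1]^2\to\omega_1$ such that for every $F:[\omega_1]^2\to\omega_1$, some proper forcing adds a strictly increasing $h:\omega_1\to\omega_1$ with*
$$F(\alpha,\beta)=u(h(\alpha),h(\beta))\qquad(\alpha<\beta<\omega_1).$$
*Under BPFA such an $h$ exists for every $F$. In particular, PFA implies that there is a universal graph on $\omega_1$.*

For the general result, let $\mathcal K$ be a class of finite structures in a relational language. We assume that $\mathcal K$ is closed under isomorphisms and substructures and has a nonempty member. A *$\mathcal K$-structure* is a structure whose finite substructures all lie in $\mathcal K$. Consider the following property.

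> **(Am)** Let $B\in\mathcal K$, $X,Y\subseteq B$ and $w\notin B$. Let $P,Q\in\mathcal K$ have universes $X\cup\{w\}$ and $Y\cup\{w\}$. If any two of $B,P,Q$ agree on the intersection of their universes, then all three are substructures of a member of $\mathcal K$ with universe $B\cup\{w\}$.

This follows from disjoint amalgamation for pairs and for $\mathcal P^-(3)$-diagrams: first amalgamate $B{\restriction}(X\cup Y)$, $P$ and $Q$, and then amalgamate the result with $B$.

**Theorem B.** *Assume BPFA. If $\mathcal K$ satisfies (Am) and has at most $\aleph_1$ isomorphism types, then there is a $\mathcal K$-structure of size $\aleph_1$ into which every $\mathcal K$-structure of size $\aleph_1$ embeds.*

Examples are tournaments, $k$-uniform hypergraphs, and $k$-uniform hypergraphs with no complete subhypergraph on $n$ vertices, where $n>k\ge3$.

Another example is the class of finite structures in which each $n$-tuple satisfies exactly one of $\aleph_1$ given relations. So BPFA gives, for each $n$, a function $\Phi:\omega_1^n\to\omega_1$ such that every function $\omega_1^n\to\omega_1$ has the form $\Phi(h(\alpha_1),\dots,h(\alpha_n))$.

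Property (Am) cannot be weakened to disjoint amalgamation. Kojman and Shelah [KS, Theorem 1.6] found a class with disjoint amalgamation and countably many isomorphism types which has a universal structure of size $\aleph_1$ only if CH holds.

**Theorem C.** *If ZFC is consistent, then so is ZFC $+$ MA $+$ $2^{\aleph_0}=\aleph_2$ together with the conclusions drawn from BPFA in Theorems A and B. The existence of a universal graph on $\omega_1$, and of a universal function $\omega_1\times\omega_1\to\omega_1$, is independent of MA $+\ \neg$CH.*

### The method

To embed a graph with finite conditions, one must be able to find a vertex with prescribed connections to finitely many higher vertices. Each of our vertices carries a pair $(\xi,\eta)$ of countable ordinals.

Through a coherent sequence, $\xi$ communicates one large integer $m$ to all the higher vertices in question. Then $\eta$ sends them a message through Moore's oscillation function. They receive slightly different numbers, but the discrepancy has a bound that is known before $m$ is chosen. A code that tolerates errors of size $m$ therefore delivers the same message to all of them.

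The main outside ingredient is Moore's theorem [Mo]. The idea of exploiting bounded differences of oscillations comes from Peng and Wu [PW], who obtained strong colourings for tuples of any fixed length. The forcing uses Todorčević's method of models as side conditions [T1], and Baumgartner's device of separating a point from its image by a club [B].

## 2. A colouring in ZFC

We identify finite sets of ordinals with their increasing enumerations.

From any ladder system on $\omega_1$, Moore [Mo] defines by recursion functions $e_\beta:\beta\to\omega$ and finite sets $L(\alpha,\beta)\subseteq\alpha$, for $\alpha\le\beta<\omega_1$, with $L(\alpha,\alpha)=\emptyset$. For $\alpha<\beta$, the number $\operatorname{osc}(\alpha,\beta)$ counts the pairs $\zeta<\zeta'$ of consecutive elements of $L(\alpha,\beta)$ such that
$$e_\alpha(\zeta)\le e_\beta(\zeta)\quad\text{and}\quad e_\alpha(\zeta')>e_\beta(\zeta').$$
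We use the following results from §§2 and 4 of [Mo]. The first is due to Todorčević [T2].

**(M1)** Each $e_\beta$ is finite-to-one. If $\beta<\gamma$, then $e_\beta$ and $e_\gamma{\restriction}\beta$ differ in finitely many places.

**(M2)** If $\alpha\le\beta\le\gamma$ and $L(\beta,\gamma)$ lies entirely below $L(\alpha,\beta)$, then $L(\alpha,\gamma)=L(\beta,\gamma)\cup L(\alpha,\beta)$. If $\lambda$ is a limit ordinal, then $\min L(\alpha,\lambda)\to\lambda$ as $\alpha\to\lambda$.

**(M3)** If $X,Y\subseteq\omega_1$ are uncountable, then $\{\operatorname{osc}(\alpha,\beta):\alpha\in X,\ \beta\in Y,\ \alpha<\beta\}$ contains arbitrarily long intervals of integers.

**Lemma 2.1** (cf. [PW]). *If $\beta<\gamma<\omega_1$, then $|\operatorname{osc}(\alpha,\beta)-\operatorname{osc}(\alpha,\gamma)|$ is bounded as $\alpha$ ranges over $\beta$.*

*Proof.* Otherwise the difference tends to infinity along a strictly increasing sequence $(\alpha_n)$, with supremum $\lambda\le\beta$. Let $\nu\in\{\beta,\gamma\}$. For large $n$, the set $L(\alpha_n,\lambda)$ lies above $L(\lambda,\nu)$ and above all disagreements of $e_\lambda$ and $e_\nu$. Then $L(\alpha_n,\nu)$ consists of $L(\lambda,\nu)$ followed by $L(\alpha_n,\lambda)$, and so
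$$0\le \operatorname{osc}(\alpha_n,\nu)-\operatorname{osc}(\alpha_n,\lambda)\le|L(\lambda,\nu)|.$$
Applying this to both values of $\nu$ gives a contradiction. ∎

**Lemma 2.2.** *For every uncountable $X\subseteq\omega_1$, all sufficiently large $\delta<\omega_1$ have the following property. For every $\beta\in[\delta,\omega_1)$ and all integers $k\ge1$ and $i$, there is $\eta\in X\cap\delta$ with $\operatorname{osc}(\eta,\beta)\equiv i\pmod k$.*

*Proof.* The property persists as $\delta$ increases, so it suffices to find one $\delta$ for fixed $k$ and $i$. Suppose there is none. For each $\delta$ choose $\beta_\delta\ge\delta$ such that $\operatorname{osc}(\eta,\beta_\delta)\not\equiv i\pmod k$ for all $\eta\in X\cap\delta$.

For $\nu<\omega_1$, recursively choose $\eta_\nu\in X$ above all $\beta_{\eta_\mu+1}$ with $\mu<\nu$. If $\eta_\nu<\beta_{\eta_\mu+1}$, then $\nu\le\mu$, and hence $\operatorname{osc}(\eta_\nu,\beta_{\eta_\mu+1})\not\equiv i\pmod k$. This contradicts (M3) for the sets $\{\eta_\nu:\nu<\omega_1\}$ and $\{\beta_{\eta_\mu+1}:\mu<\omega_1\}$. ∎

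For $A\subseteq[\omega_1]^2$, put $A_\xi=\{\eta>\xi:(\xi,\eta)\in A\}$. Call $A$ **large** if $A_\xi$ is uncountable for uncountably many $\xi$.

**Theorem 2.3.** *There is a sequence $c=\langle c_\tau:\tau<\omega_1\rangle$ of functions $c_\tau:[\tau]^2\to\omega_1$ with the following properties.*

**(C1)** *For every finite partial function $t$ from $[\omega_1]^2$ to $\omega_1$, the set $\{\tau:t\subseteq c_\tau\}$ is stationary.*

**(C2)** *For every large $A$ there is $\delta<\omega_1$ such that, whenever $\delta\le\tau_1<\dots<\tau_n<\omega_1$ and $\zeta_j<\tau_j$ for $1\le j\le n$, some $a\in A\cap[\delta]^2$ satisfies $c_{\tau_j}(a)=\zeta_j$ for all $j$.*

*Proof.* Fix distinct reals $r_\tau\in2^\omega$ and surjections $\pi_\tau:\omega\to\tau$, for $0<\tau<\omega_1$. For each $m<\omega$, list all functions from $\{0,1\}^m$ to $\{0,\dots,m\}$ as $f^m_i$ $(i<\ell_m)$. Given $\xi<\eta<\tau$, put
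$$m=e_\tau(\xi),\qquad i=\Big\lfloor\frac{\operatorname{osc}(\eta,\tau)}{2m+1}\Big\rfloor \bmod \ell_m,\qquad d_\tau(\xi,\eta)=\pi_\tau\big(f^m_i(r_\tau{\restriction}m)\big).$$
We first show that $\langle d_\tau\rangle$ satisfies (C2), with infinitely many witnesses $a$ in each instance.

Let $A$ be large. Choose a countably infinite set $Z$ such that $A_\xi$ is uncountable for all $\xi\in Z$. Choose $\delta>\sup Z$ satisfying Lemma 2.2 for all these sets $A_\xi$.

Let $\tau_j$ and $\zeta_j$ be given, and pick $k_j$ with $\pi_{\tau_j}(k_j)=\zeta_j$. By Lemma 2.1 there is $m_0\ge\max_jk_j$ such that the sequences $r_{\tau_j}{\restriction}m_0$ are distinct and
$$|\operatorname{osc}(\eta,\tau_j)-\operatorname{osc}(\eta,\tau_1)|\le m_0\qquad(\eta<\delta,\ 1\le j\le n).\tag{1}$$

By (M1), for all but finitely many $\xi\in Z$, the numbers $e_{\tau_j}(\xi)$ have a common value $m\ge m_0$. Fix any such $\xi$. Choose $i<\ell_m$ with $f^m_i(r_{\tau_j}{\restriction}m)=k_j$ for all $j$. Then choose $\eta\in A_\xi\cap\delta$ with
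$$\operatorname{osc}(\eta,\tau_1)\equiv(2m+1)i+m\pmod{(2m+1)\ell_m}.$$
By (1), the residue of every $\operatorname{osc}(\eta,\tau_j)$ lies between $(2m+1)i$ and $(2m+1)i+2m$. So the definition of $d_{\tau_j}(\xi,\eta)$ uses this $m$ and this $i$ for every $j$, and $d_{\tau_j}(\xi,\eta)=\zeta_j$.

Now partition $\omega_1$ into stationary sets $S_t$, indexed by the finite partial functions in (C1). If $\tau\in S_t$ and $\operatorname{dom}t\subseteq[\tau]^2$, obtain $c_\tau$ by overwriting $d_\tau$ with $t$. Otherwise let $c_\tau=d_\tau$. This ensures (C1). Each $d_\tau$ is changed in only finitely many places, so (C2) still holds. ∎

We fix this $c$ for the rest of the paper.

## 3. The forcing

Let $W=[\omega_1]^3$, and call its elements *vertices*. For a vertex $v=(\tau,\xi,\eta)$, write $\tau(v)=\tau$ and $a(v)=(\xi,\eta)$. Write $v<w$ if $\max v<\min w$, and in that case define
$$U(v,w)=c_{\tau(w)}(a(v)).$$
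A partial function $h$ from $\omega_1$ to $W$ is *increasing* if $h(\alpha)<h(\beta)$ whenever $\alpha<\beta$ are in its domain.

**Definition.** An **extension system** is a family $\mathcal S$ of finite increasing partial functions from $\omega_1$ to $W$ satisfying the following.

**(S0)** $\emptyset\in\mathcal S$, and $h{\restriction}\alpha\in\mathcal S$ whenever $h\in\mathcal S$ and $\alpha<\omega_1$.

**(S1)** If $h\in\mathcal S$ and $\operatorname{dom}h\subseteq\alpha<\omega_1$, then there are uncountably many $\tau$ such that $h\cup\{(\alpha,v)\}\in\mathcal S$ for every vertex $v$ with $\tau(v)=\tau$.

**(S2)** If $h\in\mathcal S$ and $\alpha\in\omega_1\setminus\operatorname{dom}h$, then there are ordinals $\zeta_\beta<\tau(h(\beta))$, for the $\beta\in\operatorname{dom}h$ above $\alpha$, with the following property. Suppose that $(h{\restriction}\alpha)\cup\{(\alpha,v)\}\in\mathcal S$, and that $v<h(\beta)$ and $U(v,h(\beta))=\zeta_\beta$ for all these $\beta$. Then $h\cup\{(\alpha,v)\}\in\mathcal S$.

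A **thread** for $\mathcal S$ is a total function $H:\omega_1\to W$ each of whose finite subsets is contained in a member of $\mathcal S$.

**Theorem 3.1.** *For every extension system there is a proper forcing that adds a thread. Under BPFA every extension system has a thread.*

Fix an extension system $\mathcal S$.

### Models

A *model* is a countable $N\prec H(\omega_2)$ with $c,\mathcal S\in N$. Put $\delta_N=N\cap\omega_1$. The next lemma is the only place where (C2) is used.

**Lemma 3.2.** *Let $N$ be a model, $h\in\mathcal S$ and $\alpha\notin\operatorname{dom}h$. Suppose that $\tau(h(\beta))\ge\delta_N$ for all $\beta\in\operatorname{dom}h$ above $\alpha$. Let $\tau<\delta_N$, and let $A\in N$ be a large set such that*
$$(h{\restriction}\alpha)\cup\{(\alpha,(\tau,\xi,\eta))\}\in\mathcal S\quad\text{for all }(\xi,\eta)\in A.$$
*Then $h\cup\{(\alpha,(\tau,\xi,\eta))\}\in\mathcal S$ for some $(\xi,\eta)\in A\cap N$.*

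*Proof.* By elementarity, (C2) holds for $A$ with some $\delta<\delta_N$. Apply it to the distinct ordinals $\tau(h(\beta))$, for $\beta>\alpha$, and the values $\zeta_\beta$ given by (S2). The resulting vertex lies below $\delta_N$, hence below all these $h(\beta)$, so (S2) applies. If there is no such $\beta$, any element of $A\cap N$ works. ∎

By recursion on $\alpha<\omega_1$, let $\mathcal M_\alpha$ be the set of models $N$ such that, for every $\beta<\alpha$, each element of $N$ belongs to some $M\in\mathcal M_\beta\cap N$.

Every $z\in H(\omega_2)$ belongs to a member of $\mathcal M_\alpha$. This is clear for $\alpha=0$. For $\alpha>0$, argue by induction and take the union of a chain $z\in M_0\in M_1\in\cdots$ that meets each $\mathcal M_\beta$, $\beta<\alpha$, infinitely often.

Fix a sufficiently large regular $\theta$. Elementarity now gives:

$(\ast)$ If $N^*\prec H(\theta)$ is countable and $c,\mathcal S\in N^*$, then $N=N^*\cap H(\omega_2)$ belongs to $\mathcal M_{\delta_N}$.

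Let $\overline N$ denote the transitive collapse of a model $N$. If $x=\overline N$, put $\delta_x=\delta_N$ and $x^-=N\cap H(\omega_1)$. These depend only on $x$, being its versions of $\omega_1$ and $H(\omega_1)$. The set $x^-$ is transitive. The closed unbounded subsets of $\delta_x$ that belong to $x$ are exactly the sets $C\cap\delta_x$, where $C\in N$ is a club in $\omega_1$.

### Conditions

A club $C$ *separates* a vertex $(\tau,\xi,\eta)$ if it meets both intervals $(\tau,\xi]$ and $(\xi,\eta]$.

A condition in $\mathbb P=\mathbb P_{\mathcal S}$ is a pair $p=(s_p,C_p)$. Here $C_p\subseteq\omega_1$ is a club, and $s_p$ is a finite set of *entries* $(\alpha_i,x_i,v_i)$, $i<n$, with $\alpha_0<\dots<\alpha_{n-1}$. We require:

**(P1)** $h_p=\{(\alpha_i,v_i):i<n\}$ belongs to $\mathcal S$.

**(P2)** $x_i$ is the collapse of a member of $\mathcal M_{\alpha_i}$, and $\alpha_i\le\delta_{x_i}\le\tau(v_i)$. If $i<j$, then $(\alpha_i,x_i,v_i)\in x_j^-$.

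**(P3)** $C_p\cap\delta_{x_i}$ belongs to $x_i$ and is unbounded in $\delta_{x_i}$.

**(P4)** $C_p$ separates every $v_i$.

Put $q\le p$ if $s_q\supseteq s_p$ and $C_q\subseteq C_p$. Note that $\mathbb P\subseteq H(\omega_2)$. We use collapses and a club, in place of the models themselves, to obtain the chain condition in §6.

**Lemma 3.3.** *Suppose that $p\in N\in\mathcal M_\alpha$ and $\operatorname{dom}h_p\subseteq\alpha\le\delta_N$. Let $C\subseteq C_p$ be a club with $C\cap\delta_N=C_p\cap\delta_N$. Then $(s_p\cup\{(\alpha,\overline N,v)\},C)$ is a condition below $p$ for some $v$.*

*Proof.* Choose $\tau\ge\delta_N$ as in (S1) for $h_p$ and $\alpha$. Take any vertex $v$ with $\tau(v)=\tau$ that is separated by $C$. For the old entries, (P3) and (P4) depend only on $C\cap\delta_N$. The remaining requirements follow from $p\in N$. ∎

**Lemma 3.4.** *For each $\alpha<\omega_1$, the set $\{p:\alpha\in\operatorname{dom}h_p\}$ is dense.*

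*Proof.* Let $\alpha\notin\operatorname{dom}h_p$. If $\operatorname{dom}h_p\subseteq\alpha$, apply Lemma 3.3 with any $N\in\mathcal M_\alpha$ containing $p$ and $\alpha$.

Otherwise let $(\beta,x,w)$ be the first entry with $\beta>\alpha$, and write $x=\overline N$ with $N\in\mathcal M_\beta$. Both $\alpha$ and the set $s^-$ of earlier entries belong to $N$. By (P3), there is a club $C'\in N$ with $C'\cap\delta_N=C_p\cap\delta_N$. Choose $M\in\mathcal M_\alpha\cap N$ containing $s^-$, $\alpha$ and $C'$.

By elementarity, there is $\tau\in[\delta_M,\delta_N)$ as in (S1) for $h_p{\restriction}\alpha$ and $\alpha$. The set
$$A=\{(\xi,\eta):\tau<\xi<\eta\text{ and }C'\text{ separates }(\tau,\xi,\eta)\}$$
is large and belongs to $N$. Lemma 3.2 gives a vertex $v\in N$ with $\tau(v)=\tau$, separated by $C'$, such that $h_p\cup\{(\alpha,v)\}\in\mathcal S$.

We claim that $(s_p\cup\{(\alpha,\overline M,v)\},C_p)$ is a condition. The earlier entries lie in $\overline M^{\,-}$. The new entry lies in $x^-$, and hence in $y^-$ for the collapse $y$ in every later entry. Finally, (P3) and (P4) hold for the new entry because $C'\in M$ and $C'$ agrees with $C_p$ below $\delta_N$. ∎

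### Properness

**Lemma 3.5.** *Let $N^*$ and $N$ be as in $(\ast)$, and let $\delta=\delta_N$. Suppose that a condition $q$ has an entry of the form $(\delta,\overline N,w)$, and that $C_q\setminus\delta\subseteq E$ for every club $E\in N$. Then $q$ is $(N^*,\mathbb P)$-generic.*

*Proof.* Let $D\in N^*$ be dense. The hypotheses pass to extensions of $q$. So it suffices to assume $q\in D$ and find $r\in D\cap N^*$ compatible with $q$.

Let $s^-$ be the set of entries of $q$ with first coordinate below $\delta$. Then $s^-\in N$. List the other entries in order as $(\alpha_i,x_i,w_i)$, $i<n$, so that $\alpha_0=\delta$ and $x_0=\overline N$. Choose a club $C'\in N$ with $C'\cap\delta=C_q\cap\delta$. Our hypothesis gives $C_q\subseteq C'$.

*Step 1: a tree of copies of $q$.* Let $T_n$ consist of the sequences $\langle(\beta_i,v_i):i<n\rangle$ for which there is $r\in D$ such that

- $C_r\subseteq C'$, and
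- $s_r$ consists of $s^-$ followed, in order, by $n$ entries of the form $(\beta_i,y_i,v_i)$.

The condition $q$ witnesses that $t^q=\langle(\alpha_i,w_i):i<n\rangle$ belongs to $T_n$.

Define $T_i$ for $i<n$ by downward recursion. For $t\in(\omega_1\times W)^i$ and $\beta,\tau<\omega_1$, let
$$A(t,\beta,\tau)=\{(\xi,\eta):\tau<\xi<\eta\text{ and }t^\frown\langle(\beta,(\tau,\xi,\eta))\rangle\in T_{i+1}\}.$$
Put $t\in T_i$ if $A(t,\beta,\tau)$ is large for some $\beta$ and $\tau$. Every member of $T_i$ extends to a member of $T_n$. All the sets $T_i$ belong to $N^*\cap H(\omega_2)=N$.

*Step 2: the empty sequence belongs to $T_0$.* By closing off, we find a club $E\in N$ with the following property. If $\gamma\in E$ and $A=A(t,\beta,\tau)$, where the parameters involve only ordinals below $\gamma$, then:

1. if $\xi<\gamma$ and $A_\xi$ is countable, then $A_\xi\subseteq\gamma$;
2. if $A$ is not large, then $A_\xi$ is countable for all $\xi\ge\gamma$.

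We show by downward induction that $t^q{\restriction}i\in T_i$. Suppose that $t^q{\restriction}(i+1)\in T_{i+1}$. Write $w_i=(\tau,\xi,\eta)$ and $A=A(t^q{\restriction}i,\alpha_i,\tau)$, so that $\eta\in A_\xi$. By (P2), the parameters of $A$ involve only ordinals $\le\tau$. By (P4), there are $\gamma,\gamma'\in C_q\setminus\delta\subseteq E$ with
$$\tau<\gamma\le\xi<\gamma'\le\eta.$$
Property 1 at $\gamma'$ shows that $A_\xi$ is uncountable. Property 2 at $\gamma$ then shows that $A$ is large. Thus $t^q{\restriction}i\in T_i$.

*Step 3: choosing a copy inside $N$.* We recursively construct sequences $t_i=\langle(\beta_j,v_j):j<i\rangle\in T_i\cap N$, for $i\le n$, such that
$$h_i=h_q\cup\{(\beta_j,v_j):j<i\}\in\mathcal S.$$
Step 2 provides $t_0$.

Given $t_i$ with $i<n$, elementarity gives $\beta_i,\tau<\delta$ such that $A=A(t_i,\beta_i,\tau)$ is large. This set belongs to $N$. Since members of $T_{i+1}$ extend to members of $T_n$, the ordinal $\beta_i$ lies above $\operatorname{dom}h_i\cap\delta$. For the same reason, and by (S0),
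$$(h_i{\restriction}\beta_i)\cup\{(\beta_i,(\tau,\xi,\eta))\}\in\mathcal S\quad\text{for all }(\xi,\eta)\in A.$$
The values of $h_i$ at arguments above $\beta_i$ are $w_0,\dots,w_{n-1}$, and $\tau(w_j)\ge\delta$ for each $j$. Lemma 3.2 therefore supplies $v_i\in N$ such that $t_{i+1}\in T_{i+1}$ and $h_{i+1}\in\mathcal S$.

*Step 4: amalgamation.* Choose $r\in D\cap N^*$ witnessing $t_n\in T_n$. Then $r\in N$. Put $C=C_r\cap C_q$. We check that $(s_r\cup s_q,C)$ is a condition; it then extends both $r$ and $q$.

Property (P1) holds because $h_n\in\mathcal S$. Property (P2) holds because all entries of $r$ belong to $x_0^-$.

Since $C_r\subseteq C'$ and $C_r\in N$, we have
$$C\cap\delta=C_r\cap\delta,\qquad C\setminus\delta=C_q\setminus\delta.$$
This gives (P4) for all entries, and (P3) for the entries of $r$. For the remaining entries,
$$C\cap\delta_{x_i}=(C_r\cap\delta)\cup\big((C_q\cap\delta_{x_i})\setminus\delta\big).$$
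This set is unbounded in $\delta_{x_i}$. It belongs to $x_i$ because $C_r\cap\delta\in x_0\subseteq x_i$ and $C_q\cap\delta_{x_i}\in x_i$. ∎

*Proof of Theorem 3.1.* Let $N^*,N,\delta$ be as in Lemma 3.5, and let $p\in\mathbb P\cap N^*$. Let $E$ be the intersection of all clubs in $N$. Then $E$ is a club containing $\delta$, so
$$C=(C_p\cap\delta)\cup(E\setminus\delta)\tag{2}$$
is a club contained in $C_p$. By $(\ast)$, we may apply Lemma 3.3 with $\alpha=\delta$ and this $C$. The resulting extension of $p$ is $(N^*,\mathbb P)$-generic by Lemma 3.5. Hence $\mathbb P$ is proper.

By Lemma 3.4, the union $\dot H$ of the functions $h_p$, for $p$ in the generic filter, is forced to be a thread.

BPFA [GS] says that in the Boolean completion of a proper poset, any $\aleph_1$ maximal antichains of size at most $\aleph_1$ are met by a filter. For each $\alpha$, the nonzero Boolean values $\|\dot H(\alpha)=v\|$, $v\in W$, form such an antichain. A filter meeting them all defines a function $H:\omega_1\to W$. Any finitely many values of $H$ are forced by a single condition, so by Lemma 3.4 they occur together in some $h_p$. Thus $H$ is a thread. ∎

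## 4. Proof of Theorem A

Fix a well-ordering $\lhd$ of $W$ of type $\omega_1$ that extends $<$. For example, order the vertices first by their maxima and then lexicographically. Identify $(W,\lhd)$ with $\omega_1$. For $v\lhd w$, let $u(v,w)=U(v,w)$ if $v<w$, and $u(v,w)=0$ otherwise.

Given $F:[\omega_1]^2\to\omega_1$, let $\mathcal S$ consist of the finite increasing $h$ such that, for each $\beta\in\operatorname{dom}h$:

- $U(h(\alpha),h(\beta))=F(\alpha,\beta)$ for all $\alpha\in\operatorname{dom}h\cap\beta$;
- $F(\alpha,\beta)<\tau(h(\beta))$ for all $\alpha<\beta$.

Property (S0) is clear. For (S1), apply (C1) to the finite function
$$a(h(\alpha'))\mapsto F(\alpha',\alpha)\qquad(\alpha'\in\operatorname{dom}h).$$
Every sufficiently large $\tau$ in the resulting stationary set works. Property (S2) holds with $\zeta_\beta=F(\alpha,\beta)$.

A thread for $\mathcal S$ is an increasing embedding of $F$ into $u$, so Theorem 3.1 gives the first two assertions. Under BPFA, the graph whose edges are the pairs of $u$-colour $1$ is therefore universal. ∎

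## 5. Proof of Theorem B

We read the colours $U(v,w)$ as instructions for building a $\mathcal K$-structure $\mathfrak U$ on $W$.

There are $\aleph_1$ pairs $(\sigma,P)$ in which $\sigma$ is a finite sequence of vertices and $P\in\mathcal K$ has a natural number as its universe. Fix an injection $(\sigma,P)\mapsto\ulcorner\sigma,P\urcorner$ of these pairs into $\omega_1$.

For a vertex $w$, let $R_w$ be the member of $\mathcal K$ with universe $\{0\}$ such that $c_{\tau(w)}(0,1)=\ulcorner\emptyset,R_w\urcorner$, if there is one. Otherwise let $R_w$ be a fixed member of $\mathcal K$ with that universe.

### The structure $\mathfrak U$

We proceed by recursion along $\lhd$. Suppose that $\mathfrak U$ has been defined, as a $\mathcal K$-structure, on the countable set $B_w=\{v:v\lhd w\}$.

Let $n\ge0$, let $v_1,\dots,v_n<w$ be distinct vertices listed in any order, and let $P\in\mathcal K$ have universe $\{0,\dots,n\}$. Call $(\langle v_1,\dots,v_n\rangle,P)$ a **certificate for $w$** if:

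- $P{\restriction}\{0\}=R_w$;
- $i\mapsto v_i$ embeds $P{\restriction}\{1,\dots,n\}$ into $\mathfrak U$;
- $U(v_i,w)=\ulcorner\langle v_1,\dots,v_{i-1}\rangle,P{\restriction}\{0,\dots,i\}\urcorner$ for $1\le i\le n$.

We shall extend $\mathfrak U$ to $B_w\cup\{w\}$ so that:

$(\dagger)$ For every certificate for $w$, the map $0\mapsto w$, $i\mapsto v_i$ embeds $P$ into $\mathfrak U$.

Initial segments of certificates are certificates. A vertex $v$ is the last term of at most one certificate for $w$, since $U(v,w)$ determines that certificate. If there is one, call $v$ *active*. In that case let $X_v$ be its set of terms, and let $P_v$ be the corresponding copy of $P$ on $X_v\cup\{w\}$. If $v'\in X_v$, then $v'$ is active and $P_{v'}$ is a substructure of $P_v$.

Enumerate $B_w$ as $b_0,b_1,\dots$, in length at most $\omega$, so that each active $v$ comes after the other members of the finite set $X_v$. We build an increasing chain of structures $Q_k\in\mathcal K$ on the sets $\{b_i:i<k\}\cup\{w\}$. Each $Q_k$ will agree with $\mathfrak U$ on $\{b_i:i<k\}$ and contain $P_{b_i}$ for every active $b_i$ with $i<k$.

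Let $Q_0$ be the copy of $R_w$ on $\{w\}$. If $b_k$ is active, obtain $Q_{k+1}$ by applying (Am) to
$$\mathfrak U{\restriction}\{b_0,\dots,b_k\},\qquad Q_k,\qquad P_{b_k}.$$
The last two structures agree with the first. They also agree with each other: on the intersection of their universes, both induce $P_v$, where $v$ is the term preceding $b_k$ in its certificate, or $Q_0$ if there is no such term. If $b_k$ is not active, use $Q_0$ in place of $P_{b_k}$.

The union of the $Q_k$ is a $\mathcal K$-structure satisfying $(\dagger)$. This completes the recursion.

### Universality

Let $\mathfrak G$ be a $\mathcal K$-structure on $\omega_1$. For distinct $\beta,\alpha_1,\dots,\alpha_n$, let $\mathfrak G[\beta,\alpha_1,\dots,\alpha_n]$ be the structure on $\{0,\dots,n\}$ for which $0\mapsto\beta$, $i\mapsto\alpha_i$ is an embedding into $\mathfrak G$.

For each $\beta$, choose a club $E_\beta$ such that $\ulcorner\sigma,P\urcorner<\tau$ whenever $\tau\in E_\beta$, all terms of $\sigma$ lie in $[\tau]^3$, and $P$ embeds into the countable structure $\mathfrak G{\restriction}(\beta+1)$.

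Let $\mathcal S$ consist of the finite increasing partial embeddings $h$ of $\mathfrak G$ into $\mathfrak U$ such that, for each $\beta\in\operatorname{dom}h$:

- $\tau(h(\beta))\in E_\beta$;
- for some enumeration $\alpha_1,\dots,\alpha_n$ of $\operatorname{dom}h\cap\beta$, not necessarily increasing, the pair
$$\big(\langle h(\alpha_1),\dots,h(\alpha_n)\rangle,\ \mathfrak G[\beta,\alpha_1,\dots,\alpha_n]\big)$$
is a certificate for $h(\beta)$.

We check that $\mathcal S$ is an extension system. Property (S0) is clear.

For (S1), let $h\in\mathcal S$ and $\operatorname{dom}h=\{\alpha_1,\dots,\alpha_n\}\subseteq\alpha$. The pairs $(0,1),a(h(\alpha_1)),\dots,a(h(\alpha_n))$ are distinct. By (C1), there are uncountably many $\tau\in E_\alpha$ above the range of $h$ such that $c_\tau(0,1)=\ulcorner\emptyset,\mathfrak G[\alpha]\urcorner$ and
$$c_\tau(a(h(\alpha_i)))=\ulcorner\langle h(\alpha_1),\dots,h(\alpha_{i-1})\rangle,\ \mathfrak G[\alpha,\alpha_1,\dots,\alpha_i]\urcorner\qquad(1\le i\le n).$$
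Every vertex $v$ with $\tau(v)=\tau$ then has the required certificate. By $(\dagger)$, $h\cup\{(\alpha,v)\}$ is an embedding, so it belongs to $\mathcal S$.

For (S2), let $h\in\mathcal S$ and $\alpha\notin\operatorname{dom}h$. For each $\beta\in\operatorname{dom}h$ above $\alpha$, take an enumeration $\alpha_1,\dots,\alpha_n$ as in the definition of $\mathcal S$, and put
$$\zeta_\beta=\ulcorner\langle h(\alpha_1),\dots,h(\alpha_n)\rangle,\ \mathfrak G[\beta,\alpha_1,\dots,\alpha_n,\alpha]\urcorner.$$
Then $\zeta_\beta<\tau(h(\beta))$, because $\tau(h(\beta))\in E_\beta$.

Suppose that $v$ satisfies the hypotheses in (S2), and let $h'=h\cup\{(\alpha,v)\}$. We know that $h'{\restriction}(\alpha+1)\in\mathcal S$. Consider the $\beta\in\operatorname{dom}h$ above $\alpha$ in increasing order, and assume inductively that $h'{\restriction}\beta\in\mathcal S$. Since $h'{\restriction}\beta$ is an embedding and $U(v,h(\beta))=\zeta_\beta$, the pair
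$$\big(\langle h(\alpha_1),\dots,h(\alpha_n),v\rangle,\ \mathfrak G[\beta,\alpha_1,\dots,\alpha_n,\alpha]\big)$$
is a certificate for $h(\beta)$. By $(\dagger)$, $h'{\restriction}(\beta+1)$ is an embedding, and so it belongs to $\mathcal S$. It follows that $h'\in\mathcal S$.

By Theorem 3.1, $\mathcal S$ has a thread, and a thread embeds $\mathfrak G$ into $\mathfrak U$. ∎

## 6. Proof of Theorem C

### Existence

We use Shelah's $\aleph_2$-properness isomorphism condition, or $\aleph_2$-p.i.c. [S3, Chapter VIII, §2]. The following property of a poset $\mathbb P$ implies it.

> Let $N_0,N_1\prec(H(\theta),\in,<_\theta)$ be countable and contain $\mathbb P$, where $<_\theta$ is a well-ordering. Let $\pi:N_0\to N_1$ be an isomorphism fixing $N_0\cap N_1$ pointwise, and let $p\in\mathbb P\cap N_0$. Then some $(N_0,\mathbb P)$-generic $q\le p,\pi(p)$ forces that $r\in\dot G\leftrightarrow\pi(r)\in\dot G$ for all $r\in\mathbb P\cap N_0$.

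We need two facts from the same source. Proper posets of size at most $\aleph_1$ have the $\aleph_2$-p.i.c. Under CH, a countable support iteration of length $\omega_2$ of proper posets with the $\aleph_2$-p.i.c. has the $\aleph_2$-chain condition.

**Lemma 6.1.** *Each $\mathbb P_{\mathcal S}$ has the $\aleph_2$-p.i.c.*

*Proof.* Let $N_0,N_1,\pi,p$ be as above. We may assume $c,\mathcal S\in N_0\cap N_1$, by using the $<_\theta$-least parameters that give rise to the poset. Let $\delta=N_0\cap\omega_1=N_1\cap\omega_1$. The map $\pi$ fixes hereditarily countable sets. So for every condition $r\in N_0$,
$$s_{\pi(r)}=s_r\quad\text{and}\quad C_{\pi(r)}\cap\delta=C_r\cap\delta.$$

Construct $q\le p$ as in the proof of Theorem 3.1, with $N^*=N_0$, but in (2) let $E$ be the intersection of all clubs in $N_0\cup N_1$. By Lemma 3.5, $q$ is $(N_0,\mathbb P_{\mathcal S})$-generic.

Let $q'\le q$, and let $r\in N_0$ be a condition. Then $C_{q'}\setminus\delta$ is contained in both $C_r$ and $C_{\pi(r)}$. Hence $q'\le r$ if and only if $q'\le\pi(r)$. This gives $q\le\pi(p)$ and the required equivalence. ∎

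Start with a model of GCH and fix $c$ there. The same $c$ satisfies (C1) and (C2) in every proper extension. Indeed, stationary sets are preserved, and $e_\beta$ and $L$ are computed absolutely from the ladder system, so the proof of Theorem 2.3 applies in the extension.

Perform a countable support iteration of length $\omega_2$ whose iterands are ccc posets of size at most $\aleph_1$ and posets $\mathbb P_{\mathcal S}$ for extension systems $\mathcal S$. The iteration is proper and has the $\aleph_2$-chain condition. Inductively, $2^{\aleph_1}=\aleph_2$ at each stage and the iterands have size at most $\aleph_2$. Every subset of $\omega_1$ in the final model appears at an intermediate stage.

Extension systems are coded by subsets of $\omega_1$, and being an extension system is absolute between these models. The usual bookkeeping therefore ensures that, in the final model, MA holds, $2^{\aleph_0}=\aleph_2$, and every extension system has a thread. Sections 4 and 5 used BPFA only to obtain threads, so their conclusions hold in this model.

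### Non-existence

This direction is not new, and we include a short argument for completeness. We show that no ccc extension of a GCH model in which $2^{\aleph_0}\ge\aleph_3$ has a universal graph on $\omega_1$. This covers the usual model of MA $+\ 2^{\aleph_0}=\aleph_3$.

Suppose such an extension has a universal graph on $\omega_1$. By [T2] there is $t:[\omega_1]^2\to\omega$ taking every value on the pairs from each uncountable set. For $z\subseteq\omega$, let $h_z$ embed the graph $t^{-1}(z)$ into the universal graph. If $z\ne z'$, these two graphs differ on every uncountable set, so $h_z$ and $h_{z'}$ agree on only countably many arguments.

In the ground model, take names for $\aleph_3$ of these functions, below a condition forcing the above. By the ccc, for each pair of names there is $\gamma<\omega_1$ such that the two functions are forced to differ everywhere from $\gamma$ on. The Erdős–Rado relation $\aleph_3\to(\aleph_2)^2_{\aleph_1}$ holds in the ground model, and gives $\aleph_2$ names with a common $\gamma$. Their values at $\gamma$ are $\aleph_2$ distinct countable ordinals, a contradiction.

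A universal function $\omega_1\times\omega_1\to\omega_1$ would give a universal graph, so there is no such function in this model either. This proves Theorem C. ∎

## 7. A question

Triangle-free graphs, partial orders and linear orders fail (Am), and the construction in §5 does not apply to them. Does PFA imply that these classes have universal members of size $\aleph_1$?

## References

[B] J. E. Baumgartner, *All $\aleph_1$-dense sets of reals can be isomorphic*, Fund. Math. 79 (1973).

[G] O. Guzmán, *On $(1,\omega_1)$-weakly universal functions*, Fund. Math. 247 (2019); arXiv:1810.09072.

[GS] M. Goldstern and S. Shelah, *The bounded proper forcing axiom*, J. Symbolic Logic 60 (1995).

[KS] M. Kojman and S. Shelah, *Nonexistence of universal orders in many cardinals*, J. Symbolic Logic 57 (1992), 875–891.

[LMSW] P. B. Larson, A. W. Miller, J. Steprāns and W. A. R. Weiss, *Universal functions*, Fund. Math. 227 (2014); arXiv:1204.5197.

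[Me] A. H. Mekler, *Universal structures in power $\aleph_1$*, J. Symbolic Logic 55 (1990), 466–477.

[Mo] J. T. Moore, *A solution to the L space problem*, J. Amer. Math. Soc. 19 (2006); arXiv:math/0501524.

[PW] Y. Peng and L. Wu, *A Lindelöf group with non-Lindelöf square*, Adv. Math. 325 (2018).

[S1] S. Shelah, *On universal graphs without instances of CH*, Ann. Pure Appl. Logic 26 (1984).

[S2] S. Shelah, *Universal graphs without instances of CH: revisited*, Israel J. Math. 70 (1990).

[S3] S. Shelah, *Proper and Improper Forcing*, 2nd ed., Springer, 1998.

[SS] S. Shelah and J. Steprāns, *Universal graphs and functions on $\omega_1$*, Ann. Pure Appl. Logic 172 (2021), 102986.

[T1] S. Todorčević, *A note on the proper forcing axiom*, in *Axiomatic Set Theory*, Contemp. Math. 31, 1984.

[T2] S. Todorčević, *Partitioning pairs of countable ordinals*, Acta Math. 159 (1987).
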